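\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sw}{\mathsf w}
\newcommand{\Gr}{\mathscr G}
\newcommand{\So}{\mathscr S}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
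\numberwithin{equation}{section}

\title[Universality of $\SLE_2$ in 2D Random Matching]
{Universality of $\SLE_2$ in the 2D Euclidean Random Matching Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Moving one point of a bipartite matching problem changes the optimal matching along a path. For random points on the flat two-dimensional torus and every power cost $q\in(1,\infty)$, we prove that this path converges to $\SLE_2$. Finitely many such paths have the same joint limit as the branches of the uniform spanning tree, whatever the value of $q$. At every intermediate polynomial scale the limit is $\SLE_2$ for a \emph{random} conformal structure, which is Euclidean only if $q=2$. This structure is the Hessian of the parabolic Monge--Amp\`ere flow of Armegioiu, Goldman, Grotto and Trevisan, evaluated along its optimal martingale. The main step is the homogenization of a degenerate electrical network whose coefficients fluctuate on all scales.
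\end{abstract}

\maketitle

\section{Introduction}

\subsection{From Optimal Costs to Alternating Paths}

Take $n$ red points $x_1,\dots,x_n$ and $n-1$ blue points $y_1,\dots,y_{n-1}$, all independent and uniform on $\T^2=\R^2/\Z^2$, and fix $q\in(1,\infty)$. Let $\mathcal M_i$ be the matching of the blue points with the red points other than $x_i$ that minimizes the sum of the $q$-th powers of the distances. Each $\mathcal M_i$ solves an instance of the usual random bipartite matching problem, and two instances differ by the position of one red point. The symmetric difference of $\mathcal M_i$ and $\mathcal M_j$ is an alternating path from $x_i$ to $x_j$. For $a,b\in\T^2$, let $x_i$ and $x_j$ be the red points nearest to $a$ and $b$, and let
\[
 \gamma_n^q(a,b)
\]
be the polygonal line through the red points of this path.

Much is known about the optimal \emph{cost}. Its order was found in \cite{AKT}, its leading constant for $q=2$ in \cite{AST}, and its leading constant $\kappa_q$ for every finite $q\ge1$ by Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT}. See \cite{HWWM} for the square and \cite{FM} for quadratic fluctuations. The \emph{geometry} of the minimizer is expected to be conformally invariant. The simulations of \cite{CFG}, carried out on the torus for $q=2$, show excitations of dimension close to $5/4$, as for loop-erased random walk and its limit $\SLE_2$ \cite{Sch,LSW}. Caracciolo, Sicuro and Sportiello \cite{CSS} study the spanning trees formed by families of optimal matchings, and conjecture an SLE description of their paths in planar domains. We prove convergence to $\SLE_2$ on the torus, and show that it does not depend on the cost.

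Curves are considered up to reparametrization, with the uniform distance. By $\SLE_2$ on $\T^2$ between $a$ and $b$ we mean the scaling limit of loop-erased random walk from $a$ to $b$ on the square-lattice torus. Our proof includes the existence of this limit and its description by Loewner's equation.

\begin{theorem}\label{thm:macro}
For every $q\in(1,\infty)$ and $a\ne b$ in $\T^2$, the curve $\gamma_n^q(a,b)$ converges in law to $\SLE_2$ on $\T^2$ between $a$ and $b$. For distinct $a_1,\dots,a_k$, the curves $\gamma_n^q(a_i,a_j)$ converge jointly, to the same limit as the corresponding paths of the uniform spanning tree of the square-lattice torus.
\end{theorem}

The exponent $q$ reappears at every smaller polynomial scale. Let $u$ be the self-similar convex solution, constructed in \cite{AGGT}, of
\begin{equation}\label{eq:MA}
 \partial_\tau u=\tfrac12\sqrt{\det D^2u},\qquad u(0,x)=|x|^q/q,
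\end{equation}
and put $H(\tau,x)=D^2u(\tau,x)$. Let $(\sX_t)_{0\le t\le1}$ be the driftless planar diffusion started at $0$ whose instantaneous covariance is $\frac12\sqrt{\det H}\,H^{-1}$, evaluated at $(1-t,\sX_t)$. It is the optimally controlled martingale of \cite{AGGT}.

\begin{theorem}\label{thm:meso}
Let $q\in(1,\infty)$, $t\in(0,1)$ and $a\neq b$ in $\R^2$. Then, after lifting to the plane,
\[
 n^{t/2}\gamma_n^q\big(n^{-t/2}a,n^{-t/2}b\big)\Longrightarrow A^{-1}\gamma,
 \qquad A=H(1-t,\sX_t)^{1/2},
\]
where, given $\sX_t$, the curve $\gamma$ is a whole-plane $\SLE_2$ from $Aa$ to $Ab$. If $q\ne2$, the matrix $A$ is almost surely not a multiple of the identity.
\end{theorem}

We do not treat the endpoints $q=1$ and $q=\infty$, or domains with boundary.

\subsection{From the matching problem to an electrical network}

The optimal dual variables define a Laguerre tessellation of the torus, with one cell for each red point. A change of variables shows that the vector of cell areas is uniform on a simplex. It also shows that, given the tessellation, the alternating paths are the branches of a weighted spanning tree. The weights are the entries of the Hessian of the Kantorovich functional. A matrix-tree formula for dual variables was used by Mordant \cite{Mor} in the mean-field assignment problem. By Wilson's algorithm \cite{Wil}, $\gamma_n^q$ is therefore a loop-erased random walk on a random network.

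For $q=2$ this network is planar and the coordinate functions are harmonic on it. Neither property is available for $q\ne2$. Where the transport displacement equals $J$, the network has local resistivity of order $|J|^{q-2}$, anisotropic in the direction of $J$. The field $J$ solves a nonlinear problem and fluctuates on every scale, and the resistivity degenerates where $J$ is small or large.

\subsection{Homogenization along the Monge--Amp\`ere flow}

Measure lengths in units of the spacing between points. We show that a square of side $\ell$, on which $J$ has average $P$, behaves as a conductor of resistivity $H(\pi^{-1}\log\ell,P)$. On the whole torus this gives
\[
 \kappa_q\Big(\frac{\log n}{2\pi}\Big)^{q/2-1}\Id,
\]
and the isotropy of this matrix explains Theorem~\ref{thm:macro}. In other words, homogenization commutes with linearization, as it does in the uniformly convex setting of \cite{AFK}.

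Asymptotics of the cost do not suffice for this, because a set of vanishing area on which $J$ is small could short-circuit or insulate the network. We argue by induction over scales $\ell_{k+1}\approx\ell_k^\lambda$, with $\lambda$ small. In each generation the displacement follows the martingale $\sX$, and the derivative of $\sX$ with respect to its starting point supplies the correctors. Under the law biased by the energy of these correctors, $\sX$ escapes from the degenerate region. As a result, errors are halved from one generation to the next, and a crude estimate at the finest scale is enough.

The flow \eqref{eq:MA}, its martingale, and the description of gradients and solenoidal fields by stochastic integrals in the scale variable all come from \cite{AGGT}. We also need a Campanato estimate for the displacement. It belongs to the variational regularity theory begun in \cite{GO} and developed for power costs by Goldman, Koch and Trevisan \cite{GKT}. We give a compactness proof of the version that we use.

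\subsection{Return to the alternating paths}

The universality theorem of \cite{YY} for loop-erased walk requires a planar graph, and the comparison method of \cite{Koz} requires quantitative estimates that we do not have. Instead, we use the correctors to find separating curves on which a given function oscillates little. This gives enough control of harmonic functions to run the tightness argument of \cite{Sch} and the martingale argument of \cite{LSW,Zhan}.

\subsection{Notation and Organization of the Paper}

We set
\begin{gather*}
 h(z)=|z|^q/q,\quad p=q/(q-1),\quad \bar q=\max\{q,2\},\\
 L=\sqrt n,\quad \Lambda=\log L,\quad \rho=\Lambda^4,\quad \tau(\ell)=\pi^{-1}\log\ell .
\end{gather*}
From now on the torus has side $L$, and objects on it are extended periodically to $\R^2$. Dyadic squares have side $2^{-j}L$. We write $F_Q$ for the average of a field $F$ on a square $Q$, and $F_\ell$ for the field of its averages on the dyadic squares of side $\ell$. Constants, including those in $\lesssim$ and $\asymp$, may depend on $q$. A quantity is \emph{moderate} if it is at most $\exp(C(\log\Lambda)^2)$, and \emph{negligible} if it is at most $\exp(-c(\log\Lambda)^3)$. The product of a moderate and a negligible quantity is negligible.

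Section~\ref{sec:network} defines the network and homogenizes it. Section~\ref{sec:paths} relates it to the matching problem and proves the two theorems. Appendix~\ref{app} contains the estimates on the noise and the Loewner computation.

\section{A Degenerate Random Network}\label{sec:network}

Let $(m_i)$ be independent of the red points and uniform on $\{m_i\ge0,\ \sum m_i=n\}$, and put $\mu=\sum m_i\delta_{x_i}$. By Kantorovich duality there are prices $f_i$, unique up to a common constant, for which the cells
\[
 \cV_i=\{y:h(y-x_i)+f_i=\varphi(y)\},\qquad \varphi(y)=\min_j\{h(y-x_j)+f_j\},
\]
have areas $m_i$. The map $T$ equal to $x_i$ on $\cV_i$ is the optimal transport from Lebesgue measure to $\mu$. Its displacement is $J(y)=y-T(y)$, and $\nabla\varphi=\nabla h(J)$. Given the red points, the prices have a density, by Lemma~\ref{lem:exact} below. Hence, by Fubini's theorem, almost surely any three cells meet in an $\cH^1$-null set.

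On the interface $\partial_{ij}=\cV_i\cap\cV_j$, the vector
\begin{equation}\label{eq:normal}
 N_{ij}(y)=\nabla h(y-x_i)-\nabla h(y-x_j)
 =\Big(\int_0^1D^2h\big(y-sx_i-(1-s)x_j\big)ds\Big)(x_j-x_i)
\end{equation}
is normal and points out of $\cV_i$. Define the measure $dc_{ij}=|N_{ij}|^{-1}d\cH^1$ on $\partial_{ij}$. Its mass $c_{ij}$ is the \emph{conductance} of the edge $ij$.

Very close pairs of red points need a small precaution. Link red points at distance at most $1/4$, and call the components \emph{clusters}. If a cluster contains a point $x_i$ with $\cV_i\cap B(x_i,1)\neq\emptyset$, collapse the cluster onto one of its points. Leave the other clusters in place. Call the resulting positions $\tilde x_i$. They are used only to evaluate test functions.

We introduce two matrix-valued measures,
\[
 \sA=\sum_{i<j}c_{ij}\,(\tilde x_j-\tilde x_i)^{\otimes2}\,\mathrm{Unif}[\tilde x_i,\tilde x_j],
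 \qquad \sB=\sum_{i<j}N_{ij}^{\otimes2}\,dc_{ij},
\]
where $\mathrm{Unif}$ is the uniform probability on a segment. For a smooth function $F$ and a smooth vector field $V$, the Cauchy--Schwarz inequality gives, edge by edge,
\begin{equation}\label{eq:CS}
 \sum_{i<j}c_{ij}\big(F(\tilde x_j)-F(\tilde x_i)\big)^2\le\int\nabla F\cdot d\sA\,\nabla F,
 \qquad \sum_{i<j}\frac{I_{ij}^2}{c_{ij}}\le\int V\cdot d\sB\,V,
\end{equation}
where $I_{ij}=\int V\cdot N_{ij}\,dc_{ij}$ is the flux of $V$ through $\partial_{ij}$. This section is devoted to the following statement.

\begin{theorem}\label{thm:hom}
Fix $t\in[0,1)$ and put $R=L^{1-t}$. There are random matrices $\sH_n$ with
\[
 \tau(L)^{1-q/2}\,\sH_n\Longrightarrow H(1-t,\sX_t),
\]
and events of probability tending to one on which the following holds.
\begin{enumerate}
\item[(i)] For all $i$, $\cV_i\cup\{\tilde x_i\}\subset B(x_i,\rho)$. Each unit square contains at most $\Lambda$ red points, and interfaces of total length at most $\Lambda^C$. At most $R^{3/5}$ points of $B(0,\Lambda R)$ have $m_i<R^{-3/2}$.
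\item[(ii)] For each unit vector $e$ there are smooth periodic functions $\zeta,\zeta'$, with moderate gradients and bounded by $R\exp(-\sqrt\Lambda/2)$, such that for every fixed square $S$,
\begin{align*}
 \frac1{|RS|}\int_{RS}(e+\nabla\zeta)\cdot d\sA\,(e+\nabla\zeta)&\le(1+o(1))\,e\cdot\sH_n^{-1}e,\\
 \frac1{|RS|}\int_{RS}(e+\nabla^\perp\zeta')\cdot d\sB\,(e+\nabla^\perp\zeta')&\le(1+o(1))\,e\cdot\sH_ne .
\end{align*}
\end{enumerate}
\end{theorem}

\subsection{The Scale Martingale and its Linearization}

We use the following facts from \cite[Lemmas 2.8, 2.9 and Appendix A.2]{AGGT}, where $qu$ is denoted by $u_q$. With $s=|x|/\sqrt\tau$,
\[
 H(\tau,x)=\tau^{q/2-1}g(s)\Big(\Id+\beta(s)\frac{x\otimes x}{|x|^2}\Big),
 \qquad g(0)=\kappa_q,\qquad \frac{g'}g=\frac\beta s .
\]
For $q\ne2$ and $s>0$, $\beta(s)$ lies strictly between $0$ and $q-2$. At zero, $\beta=O(s^2)$ and $\beta'=O(s)$. At infinity, $\beta=q-2+O(s^{-2})$, $\beta'=O(s^{-3})$ and $g\sim s^{q-2}$. Consequently
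\begin{equation}\label{eq:H}
 H\asymp(\sqrt\tau+|x|)^{q-2}\Id,\qquad |D_xH|\lesssim\tau^{-1/2}|H|,\qquad
 H=(\Id+O(s^{-2}))D^2h(x)\ \text{ as }s\to\infty .
\end{equation}
The function $u$ is smooth for $\tau>0$, including at $x=0$. Indeed, in the variable $z=s^2$, the equation of \cite[Lemma A.1]{AGGT} for $v=\sqrt{1+\beta}-1$ reads $zv'=-v+\frac{q-2}2z+\cdots$, and it has a holomorphic solution by the Briot--Bouquet theorem.

We use a real-space form of the Gaussian structure of \cite{AGGT}. Let $\sw$ be a white noise on $(0,1)\times S^1$ with intensity $dt\,d\theta/2\pi$ and filtration $(\mathcal F_t)$. Put $e_\theta=(\cos\theta,\sin\theta)$ and $\sG=\sw(e_\theta)$. The space $L^2(S^1;\R^2)$ is the orthogonal sum of
\[
 \mathfrak g=\Big\{ce_\theta+b(\theta)e_\theta^\perp:c\in\R,\ \int b=0\Big\},\qquad
 \mathfrak s=\Big\{b(\theta)e_\theta+ce_\theta^\perp:c\in\R,\ \int b=0\Big\},
\]
and a quarter turn exchanges the two. For $1<m<\infty$, let $\Gr^m$ and $\So^m$ consist of the stochastic integrals in $L^m$ whose predictable integrands take values in $\mathfrak g$ and $\mathfrak s$ respectively. Martingale representation and the Burkholder--Davis--Gundy inequalities give, as in \cite[Lemmas 2.4 and 2.7]{AGGT},
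\begin{equation}\label{eq:hodge}
 L^m=\R^2\oplus\Gr^m\oplus\So^m,\qquad \Gr^m\perp\So^{m/(m-1)} .
\end{equation}
They also show that the $\mathcal F_t$-measurable part of $\Gr^m$ is the closed span of the \emph{elementary} variables
\begin{equation}\label{eq:elem}
 \Theta\big(\sw(g_1),\dots,\sw(g_j)\big)\,\sw(a\otimes\gamma).
\end{equation}
Here $\gamma\in\mathfrak g$ is smooth, $\Theta$ is smooth and bounded with bounded derivatives, and, for some $t_0<t$, $g_i\in C_c^\infty((0,t_0)\times S^1)$ and $a\in C_c^\infty(t_0,t)$.

For a positive definite matrix $H$, put
\[
 \Gamma_H(\theta)=\frac{\sqrt{\det H}}{e_\theta\cdot He_\theta}\,e_\theta .
\]
The identity $\fint(e_\theta\cdot He_\theta)^{-1}d\theta=(\det H)^{-1/2}$ and its derivative in $H$ give the first two of the relations
\begin{equation}\label{eq:Gamma}
 \Gamma_H-e_\theta\in\mathfrak s,\qquad
 \fint\Gamma_H^{\otimes2}=\tfrac12\sqrt{\det H}\,H^{-1},\qquad H\Gamma_H\in\mathfrak g .
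\end{equation}
The third holds because $H\Gamma_H=\sqrt{\det H}\,\big(e_\theta+\frac12\partial_\theta\log(e_\theta\cdot He_\theta)\,e_\theta^\perp\big)$. Let $\sX^x$ solve
\[
 d\sX_t=\int_{S^1}\Gamma_{H_t}(\theta)\,\sw(dt,d\theta),\qquad H_t=H(1-t,\sX_t),\qquad \sX_0=x .
\]
The coefficient is bounded, and its derivative in $x$ is $O((1-t)^{-1/2})$ by \eqref{eq:H}. Thus $\sX^x$ is defined on $[0,1]$, and $\sX^0$ is the process of Theorem~\ref{thm:meso}. Closeness to the degenerate region will be measured by
\[
 \omega(\tau,x)=\big(1+|x|/\sqrt\tau\big)^{-1/2}.
\]

\begin{lemma}\label{lem:cell}
\textup{(a)} The variable $U=\sX_1^x$ is the only element of $x+\sG+\So^q$ with $\nabla h(U)\in\R^2+\Gr^p$. Moreover $E\nabla h(U)=\nabla u(1,x)$.

\textup{(b)} There is $\lambda\in(0,1/81)$, depending only on $q$, with the following property. Let $t=1-\lambda$ and $x,v\in\R^2$. There is an $\mathcal F_t$-measurable $\sX'\in v+\So^4$ such that $\sY'=H_t\sX'$ belongs to $H_0v+\Gr^4$, and
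\begin{equation}\label{eq:contract}
 E[\sX'\cdot\sY']=v\cdot H_0v,\qquad
 E\big[\omega(\lambda,\sX_t^x)\,\sX'\cdot\sY'\big]\le\tfrac13\,\omega(1,x)\,v\cdot H_0v .
\end{equation}
\end{lemma}

\begin{proof}
Put $\sY_t=\nabla u(1-t,\sX_t)$. Differentiating \eqref{eq:MA} and using \eqref{eq:Gamma} in It\^o's formula, we see that $\sY$ is a martingale with integrand $H_t\Gamma_{H_t}\in\mathfrak g$. It converges to $\nabla h(\sX_1)$ in every $L^m$. So $\sX_1^x$ has the properties in (a). If $U$ has them too, then $E[(\nabla h(U)-\nabla h(\sX_1))\cdot(U-\sX_1)]=0$ by \eqref{eq:hodge}, whence $U=\sX_1$.

For $t<1$, let $\sX_t'$ and $\sY_t'=H_t\sX_t'$ be the derivatives of $\sX_t^x$ and $\sY_t$ with respect to $x$ in the direction $v$. They are martingales with all moments, and their integrands lie in $\mathfrak s$ and $\mathfrak g$. Hence $M_t=\sX_t'\cdot\sY_t'/(v\cdot H_0v)$ is a positive martingale of mean one. By \eqref{eq:H}, $d\langle M\rangle_t\lesssim M_t^2\,dt/(1-t)$.

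Under the probability $\widehat P$ with density $M_{1-\lambda}$, Girsanov's theorem gives $\sX$ a drift of size $O((1-t)^{-1/2})$. So, after any stopping time $t_0$,
\begin{equation}\label{eq:drift}
 \widehat E\Big[\sup_{t_0\le t\le1-\lambda}|\sX_t-\sX_{t_0}|^2\,\Big|\,\mathcal F_{t_0}\Big]\lesssim1-t_0 ,
\end{equation}
uniformly in $x$, $v$ and $\lambda$. In particular
\[
 \widehat E\,\omega(\lambda,\sX_{1-\lambda})\le\big(2\sqrt\lambda/|x|\big)^{1/2}+C|x|^{-2}.
\]
This is at most $\omega(1,x)/3$ if $\lambda$ is small and $|x|\ge K$, for a large constant $K$.

Now let $|x|\le K$. In the time $s=-\log(1-t)$, the process $\sX_t/\sqrt{1-t}$ is uniformly elliptic, and its drift is bounded on bounded sets. For any fixed $K'>K$, it therefore reaches modulus $K'$ before time $\log(1/\lambda)$ with probability tending to one as $\lambda\to0$, uniformly in $x$ and $v$. By \eqref{eq:drift}, it then keeps modulus at least $K'/2$ with probability $1-O(K'^{-2})$. Thus $\widehat E\,\omega(\lambda,\sX_{1-\lambda})\le CK'^{-1/2}+o(1)$. We choose $K'$ large and then $\lambda$ small.
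\end{proof}

\subsection{The Noise}

Let $\eta$ be a radial mollifier supported in the unit ball. Let $Z$ be the periodic gradient field of mean zero with $\dv Z=\mu*\eta-1$, and put
\[
 \nu(y,r)=1+\inf_{c\in\R^2}\Big(\fint_{B(y,r)}|Z-c|^{\bar q}\Big)^{1/\bar q}.
\]
For a scale $\ell$, write $\tau=\tau(\ell)$ and $t(z)=1-\log|z|/\log\ell$. For $g\in C_c^\infty((0,1)\times S^1)$, define
\[
 k_g(z)=\frac{g(t(z),\arg z)}{2\pi|z|},\qquad \xi(g)=\tau^{-1/2}k_g*(\mu-1).
\]
The fields $\xi(g)$ play the role of $\sw(g)$. The functions $g$, $a$, $\gamma$, $\Theta$ are always taken from fixed countable dense families, stable under the operations used below. In (N2), $\Theta$ may have polynomial growth.

Fix $\eps\in(0,1/10)$, to be chosen later. Let $\Omega_n$ be the event that $|Z|\le\Lambda^2$ everywhere, unit squares contain at most $\Lambda$ red points, and clusters have diameter at most $\Lambda^2$. A \emph{block} is a dyadic square with side in $(\rho^2/2,\rho^2]$. It is \emph{calm} if, within distance $\rho^3$ of it, these counts and diameters are at most $\Lambda^\eps$, and $\nu(y,r)\le\Lambda^\eps\sqrt{\log 2r}$ for all $r\ge1$. The next lemma is proved in Appendix~\ref{app}.

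\begin{lemma}\label{lem:noise}
The probability of $\Omega_n^c$, and the probability that a given block is not calm, are negligible. Moreover, one can declare some dyadic squares of side $\ell\in[\exp(\Lambda^\eps),L]$ to be \emph{good}, so that each fails to be good with negligible probability and the following holds along every sequence of good squares $Q$ as $n\to\infty$. Let $y_Q$ be the centre of $Q$, and regard fields as functions of $(y-y_Q)/\ell$.
\begin{enumerate}
\item[(N1)] One has $\nu(y_Q,r)\lesssim\sqrt{\log r}$ for $r\ge\ell$. There are vectors $c_Q$ such that, for each ball $B$, $m\ge2$ and $a\in C_c^\infty(0,1)$,
\[
 \limsup\fint_B\big|\tau^{-1/2}(Z-c_Q)-\xi(a\otimes e_\theta)\big|^m\le C_m\|1-a\|_{L^2(0,1)}^m .
\]
\item[(N2)] Let $t\in[0,1)$, let $g_i\in C_c^\infty((t,1)\times S^1)$, and let $\ell'\le\ell$ be dyadic with $\log\ell'/\log\ell\to1-t$. The averages of $\Theta(\xi(g_1),\dots,\xi(g_j))$ at scale $\ell'$ converge in $L^2_{\rm loc}$ to $E\,\Theta(\sw(g_1),\dots,\sw(g_j))$.
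\item[(N3)] If $k$ is a kernel $k_g$, a kernel \eqref{eq:potential}, or a derivative of one of these, then eventually $|k*(\mu-1)|\le\Lambda^2(\|k\|_2+\|k\|_\infty)$ everywhere.
\end{enumerate}
\end{lemma}

Along a sequence of good squares we use two-scale convergence, in the spirit of \cite{BMW}. A \emph{test field} $W$ is a finite sum of terms $\chi(y)\Theta(\sw(g_1),\dots,\sw(g_j))$, with $\chi\in C_c^\infty$ and $\Theta$ as in \eqref{eq:elem}. Its realization $W_n$ is obtained by replacing $\sw$ with $\xi$. Fields $F_n$ bounded in $L^m_{\rm loc}$ converge \emph{weakly} to a random field $F$ if $\int F_n\cdot W_n\to\int E[F\cdot W]$ for all $W$. They converge \emph{strongly} if
\[
 \limsup\int_B|F_n-W_n|^m\le\int_BE|F-W|^m\qquad\text{for all $W$ and all balls $B$.}
\]
By (N2) with $t=0$, bounded sequences have weakly convergent subsequences. Also, integrals of continuous functions of strongly convergent fields converge, provided the growth is of order at most $m$. By (N1), $\tau^{-1/2}(Z-c_Q)\to\sG$ strongly for every $m$.

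\begin{lemma}\label{lem:lift}
Let $t\le1$ and let $F$ be a finite sum of variables \eqref{eq:elem}. Along a sequence of good squares, in the rescaled coordinates, there are smooth functions $\zeta_n$ such that $\nabla\zeta_n\to F$ strongly for every $m$, and
\[
 |\zeta_n|\le\ell^{-c},\qquad|\nabla\zeta_n|\le C\Lambda^2,\qquad|D^2\zeta_n|\le\ell^{t-c},
\]
with $c,C>0$ depending on $F$.
\end{lemma}

\begin{proof}
Consider one term, with $\gamma=c_0e_\theta+b'(\theta)e_\theta^\perp$ and $a$ supported in $[t_1,t_2]\subset(t_0,t)$. In the original coordinates, the kernel
\begin{equation}\label{eq:potential}
 k(z)=\frac1{2\pi}\Big(a(t(z))\,b(\arg z)-c_0\log\ell\int_0^{t(z)}a\Big)
\end{equation}
is supported in $|z|\le\ell^{1-t_1}$, and $\nabla k=k_{a\otimes\gamma}-k_{a'\otimes be_\theta}/\log\ell$. Put $\psi=\tau^{-1/2}k*(\mu-1)$. By (N3),
\[
 |\psi|\le\Lambda^C\ell^{1-t_1},\quad|\nabla\psi|\lesssim\Lambda^2,\quad|D^2\psi|\le\Lambda^C\ell^{t_2-1},\quad
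 |D^i\Theta(\xi)|\le\Lambda^C\ell^{i(t_0-1)}\quad(i=1,2).
\]
Since $t_0<t_1$, the rescaling of $\Theta(\xi)\psi$ has the stated properties.
\end{proof}

\subsection{Regularity of the Displacement}

For $P\in\R^2$ and $\sigma>0$, define the tilted cost
\[
 \tilde h(z)=\frac{h(P+\sigma z)-h(P)-\sigma\nabla h(P)\cdot z}{(|P|+\sigma)^{q-2}\sigma^2}
 \asymp\Big(\frac{|P|+\sigma|z|}{|P|+\sigma}\Big)^{q-2}|z|^2 .
\]
It depends only on $P/\sigma$. This family becomes compact in $C^1_{\rm loc}$ once we add its limits as $|P|/\sigma\to\infty$, which are positive definite quadratic forms. Uniformly in the family,
\begin{equation}\label{eq:growth}
 |\nabla\tilde h(z)|\asymp\tilde h(z)/|z|,\qquad
 |z|^{\min\{q,2\}}+|\nabla\tilde h(z)|^{\min\{p,2\}}\lesssim1+\tilde h(z).
\end{equation}
We call $(P,\sigma)$ \emph{admissible} for a ball if the average of $\tilde h((J-P)/\sigma)$ over the ball is at most $1$. This property persists when $\sigma$ is increased, and it implies $\fint|J-P|\lesssim\sigma$.

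The \emph{blow-up} at $(y_0,r,P,\sigma)$ is the following change of variables. Use the coordinate $(y-y_0)/r$ in the source of $T$, and $(x-y_0+P)/r$ in its target. Replace $J$ by $(J-P)/\sigma$. Replace $Z$, viewed on the target, by $(Z-c)/\sigma$ for a constant $c$. Put $\vk=\sigma/r$. Affine terms of the cost can be absorbed in the potentials. So, for suitably redefined $f$ and $\varphi$,
\begin{equation}\label{eq:blow}
 \varphi(y)=\min_x\Big\{\vk\tilde h\Big(\frac{y-x}\vk\Big)+f(x)\Big\},\quad
 T=\mathrm{id}-\vk J,\quad \nabla\varphi=\nabla\tilde h(J),\quad
 \mu*\eta_{\vk/\sigma}=1+\vk\dv Z .
\end{equation}
The minimum is over red points and is attained at $T(y)$.

\begin{lemma}\label{lem:compare}
Consider a sequence of blow-ups with $\vk\to0$, $\sigma\to\infty$, and $\int_B(\tilde h(J)+|Z|^{\bar q})$ bounded, for a ball $B$. Normalize $\int_B\varphi=0$.

\textup{(a)} $|y-x_i|\to0$, uniformly over the pairs with $y\in\cV_i$ for which $y$ or $x_i$ lies in a given compact subset of $B$.

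\textup{(b)} Let $0\le\chi\in C_c^\infty(B)$. Let $W$ be uniformly bounded fields with $\vk\|\nabla W\|_\infty\to0$, and put $\psi=\varphi\circ(\mathrm{id}+\vk W)$. Then
\begin{equation}\label{eq:compare}
 \int\chi\tilde h(J)\le\int\Big(\chi\tilde h(W)-\chi\frac{\psi-\varphi}\vk+Z\cdot\nabla(\chi\psi)-\varphi\,\nabla\chi\cdot J\Big)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
(a) Suppose that $d=y-x_i$ has $|d|\ge c_0$. Let $w$ have the direction of $d$ and a small fixed length $c_1$. Since $\vk J\to0$ in $L^1(B)$, there is a point $y'$ with $y'-Ty'=o(1)$ within distance $o(1)$ of $y-w$, or of $x_i+w$, according to the case. Exchanging the targets of $y$ and $y'$ cannot lower the cost. Hence
\[
 \tilde h(d/\vk)\le\tilde h\big((d-w_1)/\vk\big)+\tilde h(w_2/\vk),\qquad w_1,w_2=w+o(1).
\]
Put $z=(d-w_1)/\vk$. By convexity and \eqref{eq:growth}, $\tilde h(d/\vk)-\tilde h(z)\gtrsim(c_1/\vk)\,\tilde h(z)/|z|$. On the other hand, $\tilde h(w_2/\vk)\lesssim(c_1/c_0)^{\min\{q,2\}-1}(c_1/\vk)\,\tilde h(z)/|z|$. This is a contradiction for small $c_1$.

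(b) By \eqref{eq:growth}, $\nabla\varphi$ and $\nabla\psi$ are locally bounded in the dual of $L^{\bar q}$, and $J$ is bounded in $L^{\min\{q,2\}}$. By the planar Sobolev embedding, $\varphi$ is precompact in the dual of the latter space. Since $T$ pushes Lebesgue measure to $\mu$,
\[
 \vk\int\chi(Ty)\,\tilde h(J)\,dy=\int\chi(Ty)\,\varphi(y)\,dy-\int\chi f\,d\mu .
\]
By (a), the integrals in $y$ are over a compact subset of $B$, on which $\chi\circ T=\chi-\vk(\nabla\chi+o(1))\cdot J$ uniformly. For a red point $x$ and $|x'-x|\le\vk/\sigma$, \eqref{eq:blow} gives
\[
 -f(x)\le\vk\big(\tilde h(W(x'))+o(1)\big)-\psi(x').
\]
Integrate this against $\chi(x)\,\eta_{\vk/\sigma}(x'-x)\,dx'\,d\mu(x)$. The marginal density of $x'$ is $1+\vk\dv Z$. After an integration by parts, the integral of $|\psi|$ against this density is locally bounded, so replacing $\chi(x)$ by $\chi(x')$ costs $O(\vk/\sigma)$. We obtain
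\[
 -\int\chi f\,d\mu\le\vk\int\chi\tilde h(W)-\int\chi\psi+\vk\int Z\cdot\nabla(\chi\psi)+o(\vk),
\]
and \eqref{eq:compare} follows.
\end{proof}

We need one classical regularity fact. Let $\Psi$ be $u(1,\cdot)$ or a member of the compactified family of tilted costs. Suppose that $\Psi(U)\in L^1(B_1)$, that $\dv U=0$, and that $\nabla\Psi(U)$ is a gradient. Then, for some $\alpha=\alpha(q)>0$,
\begin{equation}\label{eq:holder}
 \osc_{B_r}U\lesssim r^\alpha\inf_c\fint_{B_1}|U-c|,\qquad r\le1/2 .
\end{equation}
Indeed, up to a constant vector, $U$ is the rotated gradient of a stream function. This function is either $q$-harmonic, or is a smooth \cite{Tol} solution of a nondivergence equation whose ellipticity ratio is bounded in terms of $q$. In both cases its gradient is, up to a reflection, quasiregular with distortion bounded in terms of $q$; see \cite{Man} and \cite[Chapter 12]{GT}. Estimate \eqref{eq:holder} is the interior H\"older bound for such maps.

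\begin{lemma}\label{lem:decay}
There are $\vartheta,\delta\in(0,1/4)$ with the following property. Suppose that $(P,\sigma)$ is admissible for $B(y_0,r)$, that $\sigma\le\delta r$, and that $\nu(y_0-P,r)\le\delta\sigma$. Then some $(P',\sigma/2)$ with $|P'-P|\lesssim\sigma$ is admissible for $B(y_0,\vartheta r)$. Moreover $|y-x_i-P|\le r$ whenever $y\in\cV_i\cap B(y_0,r/2)$.
\end{lemma}

\begin{proof}
Fix $\vartheta$ and blow up a sequence of counterexamples with $\delta\to0$. Then $\vk\to0$, $\sigma\to\infty$ and $Z\to0$ in $L^{\bar q}(B_1)$. The last assertion eventually holds, by Lemma~\ref{lem:compare}(a).

Along a subsequence, $\tilde h\to\Psi$, $J\rightharpoonup U$ and $\varphi\to\bar\varphi$. For $\zeta\in C_c^\infty(B_1)$ we have
\[
 \vk^{-1}\int(\zeta-\zeta\circ T)=\int Z\cdot\nabla\zeta+o(1),
\]
so $\dv U=0$. Take for $W$ in \eqref{eq:compare} a mollification of $U$. As $\dv W=0$, the right side tends to $\int\chi\Psi(W)+\int\bar\varphi\,\nabla\chi\cdot(W-U)$. Removing the mollification gives
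\[
 \limsup\int\chi\tilde h(J)\le\int\chi\Psi(U).
\]
By strict convexity, $J\to U$ locally in measure. Hence $\nabla\bar\varphi=\nabla\Psi(U)$, and \eqref{eq:holder} applies. Thus $U_0=U(0)$ is bounded, and
\[
 \limsup\fint_{B_\vartheta}\big(\tilde h(J)-\tilde h(U_0)-\nabla\tilde h(U_0)\cdot(J-U_0)\big)\lesssim\vartheta^\alpha .
\]
Put $P'=P+\sigma U_0$. The denominators in the tilted costs for $(P,\sigma)$ and $(P',\sigma/2)$ are comparable. So, if $\vartheta$ was chosen small in terms of $q$, the pair $(P',\sigma/2)$ is eventually admissible.
\end{proof}

\begin{proposition}\label{prop:reg}
On $\Omega_n$, for large $n$, the following holds.

\textup{(a)} $\cV_i\subset B(x_i,\rho)$ for all $i$.

\textup{(b)} Every ball $B(y,r)$ with $r\ge\rho$ has an admissible pair $(P,\sigma)$ with $\sigma\lesssim\sup_{r'\ge r}(r/r')^c\,\nu(y,r')$.

\textup{(c)} Let $S$ be a calm block, contained in a dyadic square $Q$ of side $\exp(O(\Lambda^\eps))$. Then $|y-x_i-J_Q|\le\Lambda^{3\eps}$ whenever $y\in\cV_i$ and $\dist(y,S)\le\rho^2$.
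\end{proposition}

\begin{proof}
The Wasserstein distance $W_q$ from $\mu*\eta$ to Lebesgue measure is at most $q\|Z\|_q$ \cite[Theorem 2]{Led}. Hence $(P_0,\sigma_0)=(0,C\nu(y,L))$ is admissible for $B(y,L)$, with $C\ge1/\delta$. By periodicity, this also proves (b) for $r\ge L$.

Put $r_j=\vartheta^jL$. As long as $\sigma_j\le\delta r_j$, Lemma~\ref{lem:decay} gives a pair admissible for $B(y,r_{j+1})$ with
\[
 |P_{j+1}-P_j|\lesssim\sigma_j,\qquad
 \sigma_{j+1}=\max\big\{\sigma_j/2,\ \nu(y-P_{j+1},r_{j+1})/\delta\big\}.
\]
On $\Omega_n$ we have $\sigma_j\lesssim\Lambda^2$, and so $|P_j|\lesssim\Lambda^3$. The iteration continues at least until $r_j\asymp\Lambda^2$, and the last assertion of Lemma~\ref{lem:decay} gives (a). For $r_j\ge\rho$ we have $\nu(y-P_j,r_j)\lesssim\nu(y,2r_j)$, which gives (b).

In the setting of (c), $\sigma_j\lesssim\Lambda^\eps\sqrt{\log2r_j}$, so the iteration continues until $r_j\asymp\Lambda^{2\eps}$. Between the scale of $Q$ and this scale there are $O(\Lambda^\eps)$ steps. Each moves $P_j$ by $O(\Lambda^{3\eps/2})$, and (c) follows.
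\end{proof}

\subsection{The Local Law of the Displacement}

We now identify the displacement in a good square. The rest of the configuration enters only through the average $J_Q$.

\begin{proposition}\label{prop:local}
Consider a sequence of good squares $Q$ of side $\ell$, on $\Omega_n$. Let $\ell'\le\ell$ be dyadic, with $\log\ell'/\log\ell\to1-t$ and $t\in[0,1)$.

\textup{(a)} The fields $\tau^{-1/2}(J_{\ell'}-J_Q)$ are bounded in $L^m_{\rm loc}$ for every $m$.

\textup{(b)} If $\tau^{-1/2}J_Q\to x$, then $\tau^{-1/2}J_{\ell'}\to\sX_t^x$ strongly, for every $m$.

\textup{(c)} If $\ell=L$, then $\tau^{-1/2}J_Q\to0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:reg}(b) and (N1), the dyadic sharp maximal function of $J_{\ell'}$ in $Q$ is at most
\[
 C\sqrt\tau+C\,\mathrm M\big(|Z-c_Q|^{\bar q}\mathbf 1_{10Q}\big)^{1/\bar q},
\]
where $\mathrm M$ is the Hardy--Littlewood operator. The Fefferman--Stein inequality and (N1) with $a=0$ give (a) on $Q$. The same argument applies to the squares of side $\ell$ within distance $O(\ell)$ of $Q$, and their averages differ from $J_Q$ by $O(\sqrt\tau)$.

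For (b), blow up at $(y_Q,\ell,0,\sqrt\tau)$, so that $\tilde h=h$. By Proposition~\ref{prop:reg}(b), $J$ is bounded in $L^q_{\rm loc}$. Along a subsequence, $J$ and $\nabla\varphi$ converge weakly to random fields $U$ and $V$, and $\varphi\to\bar\varphi$ with $\nabla\bar\varphi=EV$. Put $\bar U=EU$.

\emph{The linear constraints.} Let $\zeta$ be a fixed test function, or a fixed cutoff times a function from Lemma~\ref{lem:lift}. Taylor's formula and \eqref{eq:blow} give
\[
 \int J\cdot\nabla\zeta=\int Z\cdot\nabla\zeta+O\big(\vk\rho^2\|D^2\zeta\|_\infty\big),\qquad
 \int\nabla\varphi\cdot\nabla^\perp\zeta=0 ,
\]
and the error tends to zero. In the limit, by \eqref{eq:hodge}, $\dv\bar U=0$ and, at almost every point,
\begin{equation}\label{eq:constraints}
 U\in\bar U+\sG+\So^q,\qquad V\in\nabla\bar\varphi+\Gr^p .
\end{equation}

\emph{The nonlinear relation.} Apply \eqref{eq:compare} to the realization $W_n$ of a test field $W$. This is allowed by (N3). For $0\le s\le1$, the function $\varphi\circ(\mathrm{id}+s\vk W_n)$ differs from $\varphi$ by $O(\vk)$ in $L^p_{\rm loc}$. Realizations of test fields have gradient $o(1/\vk)$, so the gradient of this function also converges weakly to $V$. Since $Z\to\sG$ strongly and $E\sG=0$, we obtain
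\[
 \limsup\int\chi h(J)\le\int\chi\,E\big[h(W)-V\cdot(W-\sG)\big]-\int\bar\varphi\,\nabla\chi\cdot\bar U .
\]
Let $W\to U$. By \eqref{eq:constraints}, $E[V\cdot(U-\sG)]=\nabla\bar\varphi\cdot\bar U$. The linear terms thus add up to $-\int\nabla(\chi\bar\varphi)\cdot\bar U=0$, and $\limsup\int\chi h(J)\le\int\chi\,Eh(U)$. By uniform convexity, $J\to U$ strongly in $L^q$. Hence $V=\nabla h(U)$, and Lemma~\ref{lem:cell}(a) gives
\[
 U=\sX_1^{\bar U},\qquad\nabla\bar\varphi=\nabla u(1,\bar U).
\]

\emph{The mean is constant.} By Proposition~\ref{prop:reg}(b) and (N1), the mean oscillation of $\bar U$ on $B_r$ is bounded uniformly in $r\ge1$. Applying \eqref{eq:holder} with $\Psi=u(1,\cdot)$ on larger and larger balls, we see that $\bar U$ is constant. Thus $\bar U=x$.

\emph{Averaging.} Consider a product of two test fields, one built from times in $(0,t)$ and the other from times in $(t,1)$. By (N3), the realization of the first is asymptotically constant on squares of side $\ell'$. By (N2), the averages of the second tend to its expectation. Such products span a dense set, and averaging contracts $L^q$. So $J_{\ell'}\to E[U\,|\,\mathcal F_t]=\sX^x_t$ strongly in $L^q$, and by (a) in every $L^m$.

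If $\ell=L$, then $\tau^{-1/2}J_Q$ is bounded, by (N1) and the first step in the proof of Proposition~\ref{prop:reg}. For any subsequential limit $x$, the constant $\nabla u(1,x)$ is the gradient of the periodic function $\bar\varphi$. Hence $x=0$.
\end{proof}

\subsection{Construction of the Correctors}

Fix $t$ and $R$ as in Theorem~\ref{thm:hom}, and $\lambda$ as in Lemma~\ref{lem:cell}. Let $\ell_k$ be the largest dyadic length not exceeding $(R\exp(-\sqrt\Lambda))^{\lambda^k}$. Let $k_*$ be the last index with $\log\ell_k\ge\Lambda^\eps$, so that
\begin{equation}\label{eq:kstar}
 k_*=(1-\eps+o(1))\frac{\log\Lambda}{\log(1/\lambda)} .
\end{equation}
Define the piecewise constant fields
\[
 H^{(k)}=H\big(\tau(\ell_k),J_{\ell_k}\big),\qquad \omega_k=\omega\big(\tau(\ell_k),J_{\ell_k}\big).
\]
On $\Omega_n$, both $H^{(k)}$ and its inverse are bounded by $\Lambda^C$. We first compare the network with the finest generation.

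\begin{lemma}\label{lem:base}
On $\Omega_n$, the interface length in a unit square and its masses for $\tr\sA$ and $\tr\sB$ are at most $\Lambda^C$. There is $C_0$, depending only on $q$, such that every calm block $S$ satisfies
\[
 \frac{\sA(S)}{|S|}\le\big(1+o(1)+\Lambda^{C_0\eps}\omega_{k_*}\big)(H^{(k_*)})^{-1},\qquad
 \frac{\sB(S)}{|S|}\le\big(1+o(1)+\Lambda^{C_0\eps}\omega_{k_*}\big)H^{(k_*)} .
\]
\end{lemma}

\begin{proof}
The matrix in \eqref{eq:normal} is comparable to $(|y-x_i|+|y-x_j|)^{q-2}\Id$. So the angle between $N_{ij}$ and $x_j-x_i$ stays away from $\pi/2$, and $\partial_{ij}$ lies on a Lipschitz graph with bounded constant.

Suppose that, near a unit square, the displacements, the counts in unit squares and the cluster diameters are at most $D\ge2$. Then at most $D^C$ interfaces meet the square, each with bounded length, and $|N_{ij}|\le D^C$ on them. Moreover $|\tilde x_i-\tilde x_j|^2/|N_{ij}|\le D^C$. Indeed, within a collapsed cluster the numerator vanishes. Within any other cluster it equals $|x_i-x_j|^2$, and $|y-x_i|\ge1$. For points in different clusters, $|y-x_i|+|y-x_j|\ge|x_i-x_j|\ge1/4$. Taking $D=\rho$ proves the first claim.

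Let $S$ be calm, and let $P$ be the value of $J_{\ell_{k_*}}$ on $S$. If $|P|\le\Lambda^{4\eps}$, Proposition~\ref{prop:reg}(c) lets us take $D=2\Lambda^{4\eps}$. This suffices, because then $H^{(k_*)}$, its inverse and $1/\omega_{k_*}$ are at most $\Lambda^{C\eps}$.

If $|P|>\Lambda^{4\eps}$, then no cluster near $S$ is collapsed. Near $S$, both $H^{(k_*)}$ and the matrix in \eqref{eq:normal} equal $(\Id+o(1))D^2h(P)$. The distributional derivative of $T$ is
\[
 DT=\sum_{i<j}(x_j-x_i)\otimes N_{ij}\,dc_{ij}=\Id-DJ .
\]
Let $\chi$ be a cutoff equal to $1$ within distance $3\rho$ of $S$ and to $0$ beyond distance $4\rho$. Then
\[
 \int\chi\,dDT=\Id\int\chi+O\Big(\Lambda^{3\eps}\int|\nabla\chi|\Big)=(\Id+o(1))|S| .
\]
The trace of this identity controls the errors made in replacing $N_{ij}$ by $D^2h(P)(x_j-x_i)$. Therefore
\begin{align*}
 \sum_{i<j}\int\chi\,(x_j-x_i)^{\otimes2}dc_{ij}&=(\Id+o(1))\,D^2h(P)^{-1}|S|,\\
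 \int\chi\,d\sB&=(\Id+o(1))\,D^2h(P)\,|S| .
\end{align*}
These two matrices dominate $\sA(S)$ and $\sB(S)$.
\end{proof}

\begin{lemma}\label{lem:step}
Fix $\delta_0>0$. For large $n$, on $\Omega_n$, let $k<k_*$, let $Q$ be a good square of side $\ell_k$, and let $|e|=1$. There is $\zeta\in C_c^\infty(Q)$ with $|\nabla\zeta|\le\Lambda^3$ and $\ell_{k+1}|D^2\zeta|\le\exp(-(\log\Lambda)^3)$, such that $Y=e+\nabla\zeta$ satisfies
\begin{align*}
 \fint_QY\cdot(H^{(k+1)})^{-1}Y&\le(1+\delta_0\omega_k)\,e\cdot(H^{(k)})^{-1}e,\\
 \fint_Q\omega_{k+1}\,Y\cdot(H^{(k+1)})^{-1}Y&\le\tfrac12\,\omega_k\,e\cdot(H^{(k)})^{-1}e .
\end{align*}
The same holds with $\nabla^\perp$ in place of $\nabla$ and without the inverses.
\end{lemma}

\begin{proof}
Suppose there is a sequence of counterexamples. Put $\tau=\tau(\ell_k)$ and $s=|J_Q|/\sqrt\tau$, and note that $\tau(\ell_{k+1})/\tau\to\lambda$.

If $s\to\infty$, take $\zeta=0$. By Proposition~\ref{prop:local}(a), $D=|J_{\ell_{k+1}}-J_Q|/\sqrt\tau$ has bounded moments of all orders on $Q$. The set $\{D>s/2\}$ thus gives a relative contribution $O(s^{-m})$ for every $m$. Off this set, $H^{(k+1)}=(\Id+O((1+D)/s))H^{(k)}$ by \eqref{eq:H}. So the two left sides are $1+O(1/s)$ and $(\lambda^{1/4}+o(1))\omega_k$ times $e\cdot(H^{(k)})^{-1}e$. Since $\omega_k\sim s^{-1/2}$ and $\lambda^{1/4}<1/3$, both inequalities eventually hold.

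Otherwise we may assume that $J_Q/\sqrt\tau\to x$ and that $e$ converges. Take $\sY'$ from Lemma~\ref{lem:cell}(b), with $v=H(1,x)^{-1}e$. Approximate $\sY'-e$ in $L^4$ by a sum $F$ of elementary variables built from times in $(0,1-\lambda)$. Lift $F$ by Lemma~\ref{lem:lift}, and multiply by a fixed cutoff $\chi$ close in $L^4$ to the indicator of the rescaled square. Since $\ell_{k+1}=\ell_k^{\lambda+o(1)}$ and $\ell_k\ge\exp(\Lambda^\eps)$, the resulting $\zeta$ satisfies the pointwise bounds. We have $Y\to e+\chi F$ strongly, and $J_{\ell_{k+1}}/\sqrt\tau\to\sX^x_{1-\lambda}$ strongly by Proposition~\ref{prop:local}(b). After multiplication by $\tau^{q/2-1}$, the two left sides therefore have limits as close as we wish to the two expectations in \eqref{eq:contract}. Both inequalities eventually hold, a contradiction.

For the second version take $v=e$ and use $\sX'$, noting that $\sX'-e$ is a rotated element of $\Gr^4$.
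\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
By \eqref{eq:kstar}, we can fix $\eps$ so small that
\begin{equation}\label{eq:eps}
 2^{-k_*}\Lambda^{C_0\eps}\longrightarrow0 .
\end{equation}
Part (i) follows from Proposition~\ref{prop:reg}(a), Lemma~\ref{lem:base}, the bound $P(m_i<s)\le s$ and Markov's inequality.

Let $Q_0$ be the dyadic square containing the origin with side in $(R/2,R]$, and put $\sH_n=H(\tau(R),J_{Q_0})$. By translation invariance, $J_{Q_0}$ has the law of the average of $J$ on a uniformly chosen square of that side. Proposition~\ref{prop:local} with $\ell=L$ thus gives $J_{Q_0}/\sqrt{\tau(L)}\Rightarrow\sX_t$, and hence the limit of $\sH_n$.

By Markov's inequality, with probability tending to one, the squares of sides $\ell_k$ that are not good and the blocks that are not calm cover a negligible fraction of $B(0,\Lambda R)$. We work on this event and on $\Omega_n$, with $Q_0$ good.

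Put $F_0(y)=e\cdot y$. Given $F_k$ and a good square $Q$ of side $\ell_k$, let $e_Q=\nabla F_k(y_Q)$. Add to $F_k$ the function given by Lemma~\ref{lem:step} for the direction of $e_Q$, multiplied by $|e_Q|$. Doing this in every good square defines $F_{k+1}$. Then $|\nabla F_k|\le(1+\Lambda^3)^k$ is moderate, and $\ell_k|D^2F_k|$ is negligible. The function $\zeta=F_{k_*}-F_0$ is bounded by a moderate multiple of $\ell_0$, as required.

Let $S'$ be the union of the squares of side $\ell_0$ that meet $RS$, and put
\[
 a_k=\fint_{S'}\nabla F_k\cdot(H^{(k)})^{-1}\nabla F_k,\qquad
 b_k=\fint_{S'}\omega_k\,\nabla F_k\cdot(H^{(k)})^{-1}\nabla F_k .
\]
The exceptional squares, and the oscillation of $\nabla F_k$ on squares of side $\ell_k$, contribute negligibly. Up to negligible errors, Lemma~\ref{lem:step} therefore gives
\[
 a_{k+1}\le a_k+\delta_0b_k,\qquad b_{k+1}\le b_k/2 .
\]
Since $b_0\le a_0$ and $a_0\ge\Lambda^{-C}$, Lemma~\ref{lem:base} yields
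\[
 \frac1{|S'|}\int_{S'}\nabla F_{k_*}\cdot d\sA\,\nabla F_{k_*}
 \le\big(1+2\delta_0+2^{-k_*}\Lambda^{C_0\eps}+o(1)\big)a_0 .
\]
Proposition~\ref{prop:local}(b), applied in $Q_0$ with $\ell'=\ell_0$, shows that $a_0=(1+o(1))\,e\cdot\sH_n^{-1}e$ in probability, uniformly in $e$. We use \eqref{eq:eps} and let $\delta_0\to0$ slowly. A diagonal argument over a countable dense family of squares $S$ gives the first inequality of (ii). The second follows in the same way from the second halves of Lemmas~\ref{lem:base} and~\ref{lem:step}.
\end{proof}

\section{Alternating Paths in 2D Random Bipartite Matching}\label{sec:paths}

\subsection{The exact law of the tree}

The next lemma does not use the results of Section~\ref{sec:network}. For any price vector $f$, normalized by $f_n=0$, we define the cells $\cV_i(f)$, their areas $m_i(f)$ and the conductances $c_{ij}(f)$ on the torus as before. For the tree property compare \cite{CSS}, and for the change of variables compare \cite{Mor}.

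\begin{lemma}\label{lem:exact}
Fix distinct red points. Almost surely there are a unique $f$ and a unique spanning tree $\mathcal T$ of the red points, with edges labelled by the blue points, such that the label of each edge $ij$ lies in $\cV_i(f)\cap\cV_j(f)$. Moreover:
\begin{enumerate}
\item[(a)] $\mathcal M_i\triangle\mathcal M_j$ follows the path from $x_i$ to $x_j$ in $\mathcal T$;
\item[(b)] $f$ has a density, and given $f$, the law of $\mathcal T$ is proportional to $\prod_{ij\in\mathcal T}c_{ij}(f)$;
\item[(c)] $(m_i(f))$ is uniform on $\{m_i\ge0,\ \sum m_i=n\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference of the costs from $y$ to two red points has nonzero gradient for almost every $y$. Its level sets are therefore null, and almost surely distinct matchings have distinct costs.

Transport unit masses at the blue points to masses $(n-1)/n$ at the red points. An extreme optimal plan is supported on a forest. No nonempty proper subset of the red points has integer mass, so this forest is a spanning tree, with $2n-2$ edges. Each blue point has degree at least two, hence exactly two. An optimal dual solution provides $f$. This proves existence.

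Conversely, given such a pair $(f,\mathcal T)$, root the tree at $x_i$ and match each label to the endpoint of its edge farther from the root. By complementary slackness this matching is $\mathcal M_i$. Its cost is $f_i$ plus a quantity independent of $i$. This proves uniqueness and (a).

For a fixed labelled tree, the label of an edge $ij$ determines $f_i-f_j$, and these differences determine $f$ by a unimodular map. We apply the coarea formula in each blue variable and sum over labellings. The joint density of $(f,\mathcal T)$ is then
\[
 \frac{(n-1)!}{n^{n-1}}\prod_{ij\in\mathcal T}c_{ij}(f),
\]
which proves (b).

The map $m=(m_1,\dots,m_{n-1})$ is the gradient of the concave function $f\mapsto\int\varphi$. The coarea formula gives $\partial m_i/\partial f_j=c_{ij}$ almost everywhere for $i\ne j$. By the matrix-tree theorem, $f$ has density $(n-1)!\,n^{1-n}|\det Dm|$. The area formula for gradients of convex functions \cite{McC} shows that the image of $|\det Dm|\,df$ under $m$ is at most Lebesgue measure on the simplex. The simplex has volume $n^{n-1}/(n-1)!$, so the total masses agree and equality holds. This is (c).
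\end{proof}

\subsection{Harmonic functions on the network}

By Skorokhod's theorem and a subsequence argument, we may now treat the networks as a deterministic sequence that satisfies Theorem~\ref{thm:hom}(i) and (ii), with $\tau(L)^{1-q/2}\sH_n\to\sH$. Nothing else about them will be used. The square lattice, with unit squares as cells, is another such sequence, for $q=2$, $\sH=\Id$ and $\zeta=\zeta'=0$.

Divide lengths by $R$ and multiply conductances by $\tau(L)^{q/2-1}$. For $t=0$ the networks live on $\Sigma=\T^2$. For $t>0$ we place a fundamental domain, centred at the origin, in the sphere $\Sigma=\R^2\cup\{\infty\}$. The estimates below are for discs and annuli embedded in $\T^2$, or contained in a fixed bounded subset of $\R^2$. We write $\E_A(g)$ for the sum of $c_{vw}(g_v-g_w)^2$ over the edges in $A$.

For a vector $e$, let $\Phi^e(v)$ be the rescaled value of $e\cdot y+\zeta(y)$ at $y=\tilde x_v$, and put $\Phi=(\Phi^{e_1},\Phi^{e_2})$. Likewise, the stream functions of the corrected flows give a smooth map $\Psi$ of the plane. Both $\Phi$ and $\Psi$ are within negligible distance of the identity. Put
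\[
 \mathfrak a=\sum_{v,w}c_{vw}|\Phi(v)-\Phi(w)|^2\delta_{v},\qquad
 \mathfrak b=dy+\sum_{i=1}^2\nabla^\perp\Psi_i\cdot d\sB\,\nabla^\perp\Psi_i,
\]
with $\sB$ normalized so that \eqref{eq:CS} still holds. By Theorem~\ref{thm:hom}(ii), every limit of $\mathfrak a$ or $\mathfrak b$ is at most $C\,dy$. From here on constants may depend on $\sH$.

\begin{lemma}\label{lem:circle}
For large $n$, let $A$ be a round annulus of width $d\ge\Lambda^{-10}$, and let $g$ be any function on the vertices. There is a set $\Pi$ of vertices in $A$ that meets every path crossing $A$ and satisfies
\[
 \osc_\Pi g\lesssim d^{-1}\,\mathfrak b(A)^{1/2}\,\E_A(g)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $z$ be the centre of $A$, and put $F=|\Psi-z|$. For almost every $s$ in the middle third of the interval of radii, the set $\{F=s\}$ contains a Jordan curve $\mathcal C_s$ that separates the two boundary circles and avoids all triple intersections of cells. The oscillation $o_s$ of $g$ over the cells meeting $\mathcal C_s$ is at most $\sum|g_v-g_w|\,\#(\mathcal C_s\cap\partial_{vw})$. By the coarea formula on the interfaces and the Cauchy--Schwarz inequality,
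\[
 \int o_s\,ds\le\sum_{vw\subset A}|g_v-g_w|\int_A|\nabla^\perp F\cdot N_{vw}|\,dc_{vw}\lesssim\E_A(g)^{1/2}\,\mathfrak b(A)^{1/2}.
\]
So $o_s$ obeys the required bound for at least half of these $s$.

A path may cross $\mathcal C_s$ without using any of these cells. We therefore let $\Pi$ consist of all vertices within distance $\rho/R$ of $\mathcal C_s$. This set meets every crossing path, since edges have length at most $2\rho/R$.

Call an edge of $A$ \emph{strong} if its conductance is at least $R^{-4/5}$, and \emph{steep} if in addition $|g_v-g_w|>R^{-1/20}\E_A(g)^{1/2}$. There are at most $R^{9/10}$ steep edges, and at most $R^{3/5}$ vertices with $m_v<R^{-3/2}$. As $\nabla F$ is moderate, the curves $\mathcal C_s$ that pass within distance $20\rho/R$ of one of these correspond to a set of $s$ of measure at most $R^{-1/10+o(1)}\ll d$. We choose $s$ outside this set.

Let $v\in\Pi$. Take $y\in\mathcal C_s$ within distance $\rho/R$ of $v$, and $w$ with $y\in\cV_w$. In the original units, the cells of $v$ and $w$ lie in the ball $B(y,4\rho)$, and at most $\Lambda^C$ cells meet this ball. Split these cells into two classes separating $v$ from $w$. By the relative isoperimetric inequality, the interface between the classes has length $\gtrsim R^{-3/4}$ in the ball. As $|N_{ij}|\le\Lambda^C$, some edge between the classes is strong. Hence $v$ and $w$ are joined by at most $\Lambda^C$ strong edges, none of them steep. Thus $|g_v-g_w|\le\E_A(g)^{1/2}$, which suffices because $\mathfrak b(A)\ge d^2$.
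\end{proof}

For a function $\chi$ on the vertices, expanding the squares gives two identities. If $g$ is harmonic or zero at each vertex of the support of $\chi$, then
\begin{equation}\label{eq:cacc}
 \E(\chi g)=\sum_{vw}c_{vw}\,g_vg_w(\chi_v-\chi_w)^2 .
\end{equation}
If $g>0$ is harmonic on the support of $\chi$, then
\begin{equation}\label{eq:logcacc}
 \E(\chi)=\sum_{vw}c_{vw}\,g_vg_w\Big(\frac{\chi_v}{g_v}-\frac{\chi_w}{g_w}\Big)^2\ge\E_{\{\chi=1\}}(\log g).
\end{equation}
We use them with smooth cutoffs composed with $\Phi$, whose energy is controlled by $\mathfrak a$.

\begin{lemma}\label{lem:harm}
Fix $r>0$ and $\delta\in(0,1/4)$. For large $n$, locally uniformly in $z$:

\textup{(a)} Let $K$ be empty or a connected set of vertices that leaves $B(z,r)$. If $0\le g\le1$ vanishes on $K$ and is harmonic in $B(z,r)\setminus K$, then $\osc_{B(z,\delta r)}g\lesssim|\log\delta|^{-1/2}$.

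\textup{(b)} If $g\ge0$ is harmonic in $B(z,r)$, then $\max_{B(z,r/4)}g\lesssim\min_{B(z,r/4)}g$.

Moreover, every locally uniform limit $g$ of harmonic functions $g_n$ satisfies $\dv(\sH^{-1}\nabla g)=0$.
\end{lemma}

\begin{proof}
In (a), $\E_{B(z,r/2)}(g)\lesssim1$ by \eqref{eq:cacc}. So one of the dyadic annuli between the radii $\delta r$ and $r/2$ carries energy $O(1/|\log\delta|)$. Apply Lemma~\ref{lem:circle} there. If $K$ can be reached from $B(z,\delta r)$ without meeting $\Pi$, then $K$ meets $\Pi$. The maximum principle now gives (a). For (b), apply \eqref{eq:logcacc} and Lemma~\ref{lem:circle} to $\log(g+c)$, use the maximum principle, and let $c\downarrow0$.

For the last claim, fix $e$. Let $V$ be the corrected solenoidal field with mean $\sH^{-1}e$, and let $I_{vw}$ be its flux. The flow $I$ is divergence free, and has locally bounded energy by \eqref{eq:CS}. The form
\[
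 [g,\chi]_e=\sum_{vw}I_{vw}\,(g_w-g_v)\,\frac{\chi_v+\chi_w}2
\]
is antisymmetric when one argument has compact support. For smooth $g$ and $\chi$ we claim that
\begin{equation}\label{eq:divcurl}
 [g\circ\Phi,\chi\circ\Phi]_e\longrightarrow-\int g\,\sH^{-1}e\cdot\nabla\chi .
\end{equation}
Indeed, let $G$ equal $g(\Phi(v))$ on $\cV_v$. By Theorem~\ref{thm:hom}, $\|V\|_\infty$ and the local total variation of $G$ are moderate, while $\Phi-\mathrm{id}$ is negligible. Up to negligible errors the left side is therefore $\int\chi V\cdot dDG=-\int G\,V\cdot\nabla\chi$, and $G$ may be replaced by $g$. Finally, $V-\sH^{-1}e$ is the rotated gradient of a negligible function. This proves \eqref{eq:divcurl}.

Take $g(y)=e\cdot y$ and $\chi\ge0$. Expanding the square, and using \eqref{eq:divcurl} and both bounds of Theorem~\ref{thm:hom}(ii), we find
\begin{equation}\label{eq:match}
 \sum_{vw}\frac{\chi_v+\chi_w}2\,\frac{\big(I_{vw}-c_{vw}(\Phi^e_w-\Phi^e_v)\big)^2}{c_{vw}}
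 \le(1-2+1)\,e\cdot\sH^{-1}e\int\chi+o(1)=o(1).
\end{equation}
The functions $g_n$ have locally bounded energy by \eqref{eq:cacc}. The chain rule and \eqref{eq:match} give, for any test function $\chi$,
\[
 0=\E(g_n,\chi\circ\Phi)=\sum_{i=1}^2\big[g_n,(\partial_i\chi)\circ\Phi\big]_{e_i}+o(1).
\]
By antisymmetry and the Cauchy--Schwarz inequality, each bracket is bounded by a constant times the supremum of its first argument. Approximating $g$ uniformly by smooth functions and using \eqref{eq:divcurl}, we conclude that $\int g\,\dv(\sH^{-1}\nabla\chi)=0$.
\end{proof}

We refer to the following case of (a) as the \emph{Beurling estimate}. If a connected set joins $B(z,\delta r)$ to the complement of $B(z,r)$, a walk started in $B(z,\delta r)$ leaves $B(z,r)$ without hitting it with probability $O(|\log\delta|^{-1/2})$.

\subsection{Convergence of the loop-erased walk}

We give $\Sigma$ the conformal structure of the metric $\sH$, for which the limits in Lemma~\ref{lem:harm} are harmonic. We will use the following monotonicity \cite[Chapter 10]{LP}: the weighted spanning tree with a set of vertices wired together can be coupled to be contained in the unwired tree.

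Let $K\not\ni\infty$ be a nondegenerate continuum in $\Sigma$, which is either a finite tree or contained in a small disc. Let $a\notin K$, outside this disc in the second case. We parametrize a simple curve $\gamma$ from $K$ to $a$ by the increment of
\[
 \frac1{\dist(a,K_s)}-\int_\Sigma\dist(z,K_s)\,dz,\qquad K_s=K\cup\gamma[0,s],
\]
using the spherical metric and area on the sphere. This clock is strictly increasing, is continuous for the Hausdorff distance, and diverges as $\gamma$ approaches $a$. For $s>0$, let $M_s$ be the positive harmonic function on the component of $a$ in $\Sigma\setminus K_s$ that equals $1$ at $a$ and vanishes on the boundary except at $\gamma(s)$. The next lemma adapts a computation of \cite{LSW,Zhan}, and is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:loewner}
There is at most one law on simple curves from $K$ to $a$, meeting $K$ only at their starting point, with the following property: for each $s_0$ and all $z$ close enough to $a$, the process $(M_s(z))_{0<s\le s_0}$ is a bounded martingale of mean one. On the sphere, this law is radial $\SLE_2$ started from harmonic measure.
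\end{lemma}

\begin{proposition}\label{prop:lerw}
Let $K_n$ be connected sets of vertices converging to $K$ in the Hausdorff distance, and let $a_n\to a$. The reversal of the loop-erased walk from $a_n$ to $K_n$ converges in law to a curve with the properties of Lemma~\ref{lem:loewner}.
\end{proposition}

\begin{proof}
\emph{Confinement.} On the sphere, wire $K_n$ together with the exterior of a large disc. By the Beurling estimate, the walk hits $K_n$ before leaving the disc with probability close to one. By monotonicity, the loop-erased walk of the statement stays in the disc with at least this probability. We may thus work in a bounded region.

\emph{Tightness.} We follow \cite[Section 3]{Sch}. Fix $\delta>0$. We show that, as $n\to\infty$ and then $\delta'\to0$, the loop-erased walk has with high probability no subarc of diameter greater than $\delta$ whose endpoints are within distance $\delta'$.

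Choose $r\ll\delta$. By the Beurling estimate, with high probability the part of the walk after its first visit within distance $10r$ of $K_n$ has diameter less than $\delta$. It remains to consider endpoints in one of finitely many discs $B(z,r)$ with $\dist(z,K)>5r$.

Consider the successive passages of the walk from $B(z,r)$ to the complement of $B(z,2r)$. Their number has a geometric tail. Indeed, by the Beurling estimate and Lemma~\ref{lem:harm}(b), after each passage the walk hits $K_n$ before $B(z,r)$ with probability bounded below. Call a \emph{strand} a maximal subarc in $B(z,2r)$ of the current loop erasure that meets $B(z,r)$. At the start of the $j$-th passage there are at most $j$ strands. Suppose that two points of $B(z,r)$ within distance $\delta'$, lying on different strands, are present for the first time at the end of this passage. Then during the passage the walk came within distance $\delta'$ of an earlier strand inside $B(z,r)$, and left $B(z,2r)$ without touching that strand. By the strong Markov property and the Beurling estimate, this has probability $O(j|\log(\delta'/r)|^{-1/2})$. The claim follows.

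Disjoint subarcs of diameter greater than $\delta$ then have $\delta'$-separated starting points, so their number is bounded. This gives tightness \cite{AB}. Every limit is simple and meets $K$ only at one endpoint.

\emph{The martingale.} Stop the reversed path when its clock first exceeds $s$. Let $\beta$ be the stopped path and $z$ its last vertex. Let $g(v)$ be the probability that the walk from $v$ first meets $K_n\cup\beta$ at $z$, and put $M^n_s(v)=g(v)/g(a_n)$. By Wilson's algorithm, for $v\notin K_n\cup\beta$, the branch from $v$ ends with $\beta$ with probability $g(v)$ times a factor independent of $v$. So $M_s^n(v)$ is a likelihood ratio, and
\begin{equation}\label{eq:L1}
 E\big[M_s^n(v);\,v\ne z\big]\le1\qquad\text{for every vertex }v .
\end{equation}
For $s\le s_0$, the stopped path avoids a fixed disc around $a$. On a smaller disc, Lemma~\ref{lem:harm}(b) bounds $M_s^n$ above and below. There it is a bounded martingale of mean one.

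\emph{A bound away from the tip.} This step replaces the boundary Harnack estimates of the planar theory. It is an iteration with well-chosen circles, in the spirit of \cite{BS}. Let $\overline M(r)$ be the maximum of $M_s^n$ outside $B(z,r)$. Let $\mathcal I$ be the integral of $M^n_s$ against $\mathfrak a$ over the vertices $v\neq z$ of a large fixed bounded region. By \eqref{eq:L1}, $\mathcal I$ is tight, and $\overline M(r)\le n^2$ for all $r>0$ with probability tending to one.

Fix a small $r$, and let $r\le r_1<r_2\le2r$ with $r_2-r_1\ge\Lambda^{-9}$. Apply Lemma~\ref{lem:circle} in the middle third of the annulus with these radii. The set $\Pi$ meets $K_n\cup\beta$, where $M^n_s$ vanishes. The maximum principle and \eqref{eq:cacc} give
\[
 \overline M(r_2)\le\osc_\Pi M^n_s\lesssim(r_2-r_1)^{-2}\big(\overline M(r_1)\,\mathcal I\big)^{1/2}.
\]
Iterating over the radii $r+2^{-j}r$, for $0\le j\le\lceil2\log_2\Lambda\rceil$, we get
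\[
 \overline M(2r)\le C_r(1+\mathcal I)\big(1+\overline M(r)\big)^{1/\Lambda^2}.
\]
Since $n^{2/\Lambda^2}\to1$, the variables $\overline M(2r)$ are tight.

\emph{The limit.} Couple a convergent subsequence of the curves so that it converges almost surely. By the last bound and Lemma~\ref{lem:harm}, subsequential limits of $M_s^n$ exist locally uniformly away from $\gamma(s)$. They are nonnegative, harmonic off $K_s$, and vanish continuously on $K_s\setminus\{\gamma(s)\}$. On the sphere they are bounded near $\infty$, hence harmonic there. The tip of a simple curve is a single prime end, so each limit equals $M_s$. Thus $M_s^n\to M_s$ in probability near $a$, and bounded convergence preserves the martingale property. Lemma~\ref{lem:loewner} identifies the limit.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems~\ref{thm:macro} and~\ref{thm:meso}]
By Lemma~\ref{lem:exact}, the alternating paths are the paths of the weighted spanning tree of the network of Section~\ref{sec:network}. Denote by $\mathcal L_K$ the limit law in Proposition~\ref{prop:lerw}. It depends only on $K$, $a$ and the conformal structure of $\Sigma$. For $t=0$ this structure is Euclidean, since $H(1,0)=\kappa_q\Id$. For $t>0$ it becomes Euclidean after the linear map $\sH^{1/2}$.

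We first let $K\ni b$ shrink to $b$, using the square lattice. Fix $\delta'>0$. In its uniform spanning tree, all vertices of $B(b,\delta)$ are connected within $B(b,\delta')$ with probability tending to one, as the mesh and then $\delta$ tend to zero. For the tree wired outside $B(b,\delta')$ this is known \cite{ABNW,Sch}, and it transfers to the torus by monotonicity. By monotonicity again, the loop-erased walk from $a$ to a set $K_n\subset B(b,\delta)$ can be realized as a path of the unwired tree. On the above event it is within distance $2\delta'$ of the path from $a$ to $b$. Together with Proposition~\ref{prop:lerw}, this shows that the laws of the lattice paths between $a$ and $b$ form a Cauchy sequence. It also shows that $\mathcal L_K$ tends to their limit $\mathcal L$, uniformly as $K$ shrinks to $b$. On the torus, $\mathcal L$ is $\SLE_2$ between $a$ and $b$. On the sphere it is the limit of radial $\SLE_2$ in the complement of a shrinking set, which is whole-plane $\SLE_2$.

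Now consider our networks. Take $b'\ne b$ close to $b$, and let $K_n$ be the tree path between the vertices nearest to $b$ and $b'$. In the tree wired outside $B(b,\delta)$, Wilson's algorithm and the Beurling estimate connect these two vertices within the disc, with probability tending to one as $n\to\infty$ and then $b'\to b$. By monotonicity, $K_n\subset B(b,\delta)$ with at least this probability. On this event the path between $a$ and $b$ is within distance $2\delta$ of the branch from $a$ to $K_n$. Given $K_n$, that branch is a loop-erased walk. Along a subsequence, $K_n$ converges in law to a nondegenerate continuum, and Proposition~\ref{prop:lerw} applies. Letting $b'\to b$ and $\delta\to0$, we find that the path between $a$ and $b$ converges in law to $\mathcal L$. The same decomposition shows that the limit is simple.

Further branches are added one at a time by Wilson's algorithm, and Proposition~\ref{prop:lerw} applies to each. In the limit, each branch is simple and meets the previous ones only at its endpoint. The paths between the marked points therefore converge jointly, to the same limit as for the square lattice. This proves Theorem~\ref{thm:macro}.

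For $t>0$, the matrix $\sH$ has the law of $H(1-t,\sX_t)$, which gives the convergence in Theorem~\ref{thm:meso}. Since $\sX$ is a uniformly elliptic diffusion with smooth coefficients, $\sX_t\ne0$ almost surely. For $q\ne2$ the function $\beta$ in the formula for $H$ does not vanish on $(0,\infty)$, so $\sH$ is not scalar.
\end{proof}

\appendix

\section{Proofs of Technical Results}\label{app}

\subsection{Estimates on the Noise}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
Write $m_i=\varsigma E_i$, with independent standard exponential variables $E_i$ and $\varsigma=n/\sum E_i$. Put $\mu'=\sum E_i\delta_{x_i}$. Outside an event of probability $\exp(-c\Lambda^2)$ we have $|\varsigma-1|\le\Lambda/L$. For a kernel $k$ on the torus,
\[
 k*(\mu-1)=\varsigma\,k*(\mu'-1)+(\varsigma-1)\int k .
\]
Each kernel below has mean zero or range at most $L^{1-c}$, so we may replace $\mu$ by $\mu'$. Bernstein's inequality for the independent variables $E_ik(y-x_i)$ gives
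\begin{equation}\label{eq:bern}
 \|k*(\mu'-1)(y)\|_{L^m(P)}\lesssim m\big(\|k\|_2+\|k\|_\infty\big),\qquad m\ge2 .
\end{equation}
A union bound over a polynomially fine grid proves (N3).

We have $Z=K*(\mu-1)$ for an odd periodic kernel $K$. It satisfies $|K(z)|\lesssim(1+|z|)^{-1}$ and $|\nabla K(z)|\lesssim(1+|z|)^{-2}$, and $K(z)=z/(2\pi|z|^2)+O(1/L)$ for $|z|\ge1$ in a centred fundamental domain. Thus $\|K\|_2\lesssim\sqrt\Lambda$, and $\|K(\cdot+z)-K\|_2^2\lesssim\log(2+|z|)$. By \eqref{eq:bern} and Minkowski's inequality, the variables $|Z(y)|/\sqrt\Lambda$ and $\nu(y,r)/\sqrt{\log2r}$ have uniform exponential tails. The number of red points in a unit square also has an exponential tail. A given red point starts a chain of $j$ links with probability at most $(\pi/16)^j$. Union bounds now give the claims on $\Omega_n$ and on calm blocks. For $\nu$, it is enough to take dyadic radii and centres in $\Z^2$.

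For spatial averages, note that on any region of area at most $n/2$, the law of the marked points $(x_i,E_i)$ has a bounded density with respect to the marked Poisson process of intensity one. Let $F$ be a translation-covariant field that depends only on the marked points within distance $r$, and let $r\le\ell'/100$. Cut a square $Q'$ of side $\ell'$ into sixteen pieces, and use the finite range of dependence under the Poisson law on each. This gives
\begin{equation}\label{eq:LLN}
 E\Big|\fint_{Q'}F-E_{\rm Poi}F\Big|^2\lesssim(r/\ell')^2\,E_{\rm Poi}|F|^2 .
\end{equation}
Under the Poisson law, $\xi(g)$ has variance $2\|k_g\|_2^2/\tau=\iint g^2\,dt\,d\theta/2\pi$. Its higher cumulants tend to zero, since $k_g$ is bounded and $\tau\to\infty$. So the $\xi(g_i)$ converge jointly to the $\sw(g_i)$, with all moments. Apply \eqref{eq:LLN} and Markov's inequality for all dyadic $\ell'\le\ell$ that exceed the range of the kernels by a factor $\exp(\sqrt\tau)$. This proves (N2).

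For (N1), put $r=\ell\exp(-\sqrt\tau)$, and split $K=K^<+K^>$ with a smooth radial cutoff at radius $r$. For $|z|=O(\ell)$ we have $\|K^>(\cdot+z)-K^>\|_2^2\lesssim\sqrt\tau$. Put $c_Q=K^>*(\mu-1)(y_Q)$. By \eqref{eq:bern}, the $L^m(B)$ norm of $K^>*(\mu-1)-c_Q$ exceeds $\tau^{1/3}$ with probability at most $C\exp(-c\tau^{1/12})$. The kernel $K^<-k_{a\otimes e_\theta}$ is bounded and has range $O(r)$. Its squared $L^2$ norm is $\frac\tau2(\|1-a\|_2^2+o(1))$. Applying \eqref{eq:LLN} to the $m$-th power of its convolution proves the second part of (N1). The first part is the case $a=0$, applied at all larger dyadic scales.

We have imposed countably many conditions, indexed by the test functions, the balls, the exponents and a tolerance. Since $\tau\gtrsim\Lambda^\eps$, each fails with probability at most $\exp(-\Lambda^c)$ for large $n$, with $c>0$ depending on the condition. Declare $Q$ good if the first $j_n$ conditions hold, where $j_n\to\infty$ slowly enough.
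\end{proof}

\subsection{The Loewner Equation}

\begin{proof}[Proof of Lemma~\ref{lem:loewner}]
The component $\Sigma_0$ of $a$ in $\Sigma\setminus K$ is conformally the interior of a compact bordered surface, and $\gamma$ starts at a point of the border. As $s\downarrow0$, $M_s$ tends to the Poisson kernel of that point, normalized at $a$. Its expectation is $1$ near $a$, hence everywhere. By uniqueness of the Poisson representation, the starting point is distributed according to harmonic measure seen from $a$.

Fix a small $\delta$, and suppose that the tip is at distance more than $3\delta$ from $a$. Take the part of the current domain within distance $2\delta$ of the tip, and its component adjacent to the prime end of the tip. This component is simply connected. Map it onto the upper half-plane, sending the prime end to $0$. Until the curve has moved a distance $\delta$, its image is a slit. In capacity time $s$, the slit has Loewner maps $\partial_sg_s=2/(g_s-W_s)$ with $W$ continuous.

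Let $G_s$ be the Green function of the slit surface, with singularity $-\log|z-z'|$. Let $P_s(z,x)$ be its inward normal derivative in $z'$ at the real point $x$, computed in the coordinate $g_s$. By reflection, $P_s$ is analytic in $x$ near $W_s$. Hadamard's formula reads $\partial_sG_s(z,z')=-P_s(z,W_s)P_s(z',W_s)$. Taking the normal derivative in $z'$ gives
\[
 \partial_sP_s(z,x)+\partial_x\Big(\frac{2P_s(z,x)}{x-W_s}\Big)=-P_s(z,W_s)\Big(\frac2{(x-W_s)^2}+b_s(x)\Big),
\]
where $b_s$ is regular and independent of $z$. Letting $x\to W_s$, we get $\partial_sP+\partial_x^2P=-b_sP$ at $x=W_s$. Therefore $Q_s(z,x)=P_s(z,x)/P_s(a,x)$ satisfies
\[
 \partial_sQ+\partial_x^2Q+2\,\partial_x\log P_s(a,x)\,\partial_xQ=0\qquad\text{at }x=W_s,
\]
and $Q_s(z,W_s)=M_s(z)$.

As functions of $z$, $\partial_xQ$ and $\partial_x^2Q$ are harmonic, with poles of different orders at the tip. They are thus linearly independent on every open set. By the implicit function theorem, $W$ is locally a regular function of time and of one of the martingales, so it is a semimartingale. By It\^o's formula,
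\[
 dM_s(z)=\partial_xQ\,\big(dW_s-2\,\partial_x\log P_s(a,W_s)\,ds\big)+\partial_x^2Q\,\big(\tfrac12d\langle W\rangle_s-ds\big).
\]
Linear independence now forces
\[
 dW_s=\sqrt2\,dB_s+2\,\partial_x\log P_s(a,W_s)\,ds
\]
for a Brownian motion $B$. The drift is a locally bounded function of the past of $W$, so Girsanov's theorem gives uniqueness in law.

We repeat this step from the new tip. As $\gamma$ is continuous, finitely many steps bring it within distance $3\delta$ of $a$. Letting $\delta\to0$ proves uniqueness. When $\Sigma_0$ is simply connected, radial $\SLE_2$ started from harmonic measure has the stated martingale property \cite{LSW}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M. Aizenman and A. Burchard, H\"older regularity and dimension bounds for random curves, \emph{Duke Math. J.} 99 (1999).

\bibitem{ABNW} M. Aizenman, A. Burchard, C. M. Newman and D. B. Wilson, Scaling limits for minimal and random spanning trees in two dimensions, \emph{Random Structures Algorithms} 15 (1999).

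\bibitem{AKT} M. Ajtai, J. Koml\'os and G. Tusn\'ady, On optimal matchings, \emph{Combinatorica} 4 (1984).

\bibitem{AST} L. Ambrosio, F. Stra and D. Trevisan, A PDE approach to a 2-dimensional matching problem, \emph{Probab. Theory Related Fields} 173 (2019).

\bibitem{AGGT} V. Armegioiu, M. Goldman, F. Grotto and D. Trevisan, Exact asymptotics for the 2D Euclidean random matching problem, arXiv:2609.08717.

\bibitem{AFK} S. Armstrong, S. J. Ferguson and T. Kuusi, Homogenization, linearization, and large-scale regularity for nonlinear elliptic equations, \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{BS} P. Bella and M. Sch\"affner, Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations, \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{BMW} A. Bourgeat, A. Mikeli\'c and S. Wright, Stochastic two-scale convergence in the mean and applications, \emph{J. Reine Angew. Math.} 456 (1994).

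\bibitem{CFG} S. Caracciolo, R. Fabbricatore, M. Gherardi, R. Marino, G. Parisi and G. Sicuro, Criticality and conformality in the random dimer model, \emph{Phys. Rev. E} 103 (2021).

\bibitem{CSS} S. Caracciolo, G. Sicuro and A. Sportiello, Spanning trees in the Assignment Problem: two theorems and two conjectures, arXiv:2608.22308.

\bibitem{FM} S. Feng and G. Mordant, Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four, arXiv:2609.26597.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GKT} M. Goldman, L. Koch and D. Trevisan, Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem, arXiv:2611.25660.

\bibitem{GO} M. Goldman and F. Otto, A variational proof of partial regularity for optimal transportation maps, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).

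\bibitem{HWWM} W. Huang, R. Wang, Y. Wu and D. Meng, Exact endpoint asymptotics and almost-sure limits for uniform empirical measures in two dimensions, arXiv:2610.21070.

\bibitem{Koz} G. Kozma, The scaling limit of loop-erased random walk in three dimensions, \emph{Acta Math.} 199 (2007).

\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, Conformal invariance of planar loop-erased random walks and uniform spanning trees, \emph{Ann. Probab.} 32 (2004).

\bibitem{Led} M. Ledoux, On optimal matching of Gaussian samples, \emph{Zap. Nauchn. Sem. POMI} 457 (2017).

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{Man} J. J. Manfredi, $p$-harmonic functions in the plane, \emph{Proc. Amer. Math. Soc.} 103 (1988).

\bibitem{McC} R. J. McCann, A convexity principle for interacting gases, \emph{Adv. Math.} 128 (1997).

\bibitem{Mor} G. Mordant, A central limit theorem for the random assignment problem, arXiv:2608.05123.

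\bibitem{Sch} O. Schramm, Scaling limits of loop-erased random walks and uniform spanning trees, \emph{Israel J. Math.} 118 (2000).

\bibitem{Tol} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, \emph{J. Differential Equations} 51 (1984).

\bibitem{Wil} D. B. Wilson, Generating random spanning trees more quickly than the cover time, \emph{Proc. 28th ACM STOC} (1996).

\bibitem{YY} A. Yadin and A. Yehudayoff, Loop-erased random walk and Poisson kernel on planar graphs, \emph{Ann. Probab.} 39 (2011).

\bibitem{Zhan} D. Zhan, The scaling limits of planar LERW in finitely connected domains, \emph{Ann. Probab.} 36 (2008).

\end{thebibliography}

\end{document}
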